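\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\tM}{\widetilde M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Simplicial volume and integral macroscopic scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

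\begin{abstract}
We bound the simplicial volume of a closed Riemannian $d$-manifold by the integral of the $d$-th power of a pointwise growth rate of balls in the universal cover. No bound on the volumes of balls is assumed, the radius may be chosen separately at every point, and a point that is the center of a single thin ball contributes nothing. This is the macroscopic cousin of Gromov's integral scalar curvature inequality, and it strengthens a theorem of Braun and Sauer. For aspherical manifolds the same bound holds for the integral foliated simplicial volume and the $\ell^2$-Betti numbers. A variant has the asymptotically optimal constant and localizes the entropy inequality of Besson, Courtois and Gallot.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Gromov conjectured that the simplicial volume $\|M\|$ of a closed Riemannian $d$-manifold with scalar curvature at least $-1$ is bounded by a multiple of $\vol(M)$. He also proposed an integral form, which needs no hypothesis on the metric~\cite[Conjecture~3.A and Remark~(B)]{gromov-large}:
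\begin{equation}\label{eq:micro}
\|M\|\le \const(d)\int_M \max\{0,-\operatorname{scal}\}^{d/2}.
\end{equation}
A proof of~\eqref{eq:micro} is given in the recent preprint~\cite{openai}.

In the macroscopic cousin of such a statement, scalar curvature is replaced by the volumes of balls of a definite size in the universal cover $\tM$. Let $V(p,r)$ be the volume of the $r$-ball in $\tM$ around a lift of $p\in M$. Extending work of Guth~\cite{guth}, Braun and Sauer proved the cousin of the uniform conjecture~\cite[Theorem~1.1]{BS}: if $V(p,1)\le V_1$ for all $p$, then
\begin{equation}\label{eq:BS}
\|M\|\le\const(d,V_1)\cdot\vol(M).
\end{equation}
Alpert~\cite{alpert} showed that one can take $\const(d,V_1)=16^d(d!)^2V_1$. Zhang~\cite[Theorem~1.4]{zhang} obtained $\const(d)\log^d(e+V_1)$ for manifolds of systole greater than~$2$, and hence for residually finite fundamental groups. All of these bounds charge the whole of $M$ with the volume of its largest ball, and they use one radius for all points.

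Our first main theorem is the cousin of the integral inequality~\eqref{eq:micro}. Throughout, manifolds called $M$ or $N$ are closed, connected, oriented and of dimension $d\ge2$. We put $\log^+=\max\{0,\log\}$.

\begin{theorem}\label{thm:main}
For every $d$ there are constants $\epsilon(d)>0$ and $\const(d)>0$ with the following property. For a $d$-dimensional Riemannian manifold $M$ let
\[
h(p)=\inf_{r>0}\ \frac1r\,\log^+\frac{V(p,r)}{\epsilon(d)\,r^d}.
\]
Then
\[
\|M\|\le\const(d)\int_M h(p)^d\,d\vol(p).
\]
\end{theorem}

The infimum is inside the integral, and $h(p)=0$ as soon as $V(p,r)\le\epsilon(d)r^d$ for one radius $r$. Taking $r=1$ everywhere gives~\eqref{eq:BS} with the constant $\const(d)\log^+(V_1/\epsilon(d))^d$, for all fundamental groups. Letting $r\to\infty$ gives Gromov's bound of $\|M\|$ by the volume entropy~\cite{gromov-vbc}. Example~\ref{exa:cylinder} shows that the integral can stay bounded while the uniform logarithmic bounds tend to infinity at every radius.

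\begin{corollary}\label{cor:main}
There is a constant $C=C(d)>0$ such that the following holds.
\begin{enumerate}
\item If $V_{\mathrm{av}}$ is the mean value of $V(p,1)$ over $M$, then $\|M\|\le C\log^d(2+V_{\mathrm{av}})\cdot\vol(M)$.
\item If $\|M\|>0$, there is a point $p$ such that for all $r>0$
\[
V(p,r)\ge\epsilon(d)\,r^d\exp\Bigl(r\cdot\Bigl(\frac{\|M\|}{C\vol(M)}\Bigr)^{1/d}\Bigr).
\]
\end{enumerate}
\end{corollary}

Guth~\cite{guth} asked whether, for a metric on a hyperbolic manifold with $\vol(M)/\|M\|$ small, $\tM$ contains balls of greater than hyperbolic volume of every radius $r\ge1$. After partial results of Sabourau~\cite{sabourau} and Alpert~\cite{alpert-growth}, Zhang~\cite{zhang} answered this positively. Part~(2) gives the same conclusion for every $M$, with one center for all radii.

The proof works with integer coefficients. So it also gives the integral form of the results on aspherical manifolds in~\cite[Theorems~1.4 and~1.5]{BS}.

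\begin{theorem}\label{thm:foliated}
If $M$ is aspherical, then $\const(d)\int_Mh^d$ bounds the parametrised simplicial volume $|M|^\alpha$ for every free probability measure preserving action $\alpha$ of $\pi_1(M)$ on a standard probability space. It also bounds all $\ell^2$-Betti numbers of $M$ and $|\chi(M)|$.
\end{theorem}

Our last main theorem concerns the constant. Here we let thin balls contribute and put, for $A\ge2$,
\[
h_A(p)=\inf_{r>0}\ \frac1r\,\log\Bigl(A+\frac{V(p,r)}{r^d}\Bigr).
\]

\begin{theorem}\label{thm:sharp}
For every $d$ and $\delta>0$ there is $A=A(d,\delta)$ such that the following holds for every $d$-dimensional Riemannian manifold $M$.
\begin{enumerate}
\item We have $\|M\|\le(1+\delta)\sqrt{d!/d^d}\,\int_Mh_A^d$.
\item If $d\ge3$ and $f\colon M\to N$ is a continuous map to a $d$-manifold of sectional curvature at most $-1$, then
\[
(d-1)^d\,|\deg f|\,\vol(N)\le(1+\delta)\int_Mh_A^d.
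\]
\end{enumerate}
\end{theorem}

The function $h_A$ is at most the volume entropy of $M$. So part~(2) contains the inequality of Besson--Courtois--Gallot~\cite{BCG} for real hyperbolic targets. It is optimal: for a hyperbolic metric we have $h_A<d-1$ whatever $A$ is, so the statement is false for $\delta=0$.

\begin{corollary}\label{cor:guth}
For $d\ge3$ and $0<\delta<1$ there is $R(d,\delta)$ with the following property. If $g$ is a metric on a hyperbolic $d$-manifold $(M,g_{\mathrm{hyp}})$ with $\vol(M,g)\le(1-\delta)\vol(M,g_{\mathrm{hyp}})$, then there is a point $p$ with $V(p,r)>V_{\bbH^d}(r)$ for all $r\ge R(d,\delta)$.
\end{corollary}

We point out what is not proved here. We do not know whether the constant of Theorem~\ref{thm:sharp} can be combined with the vanishing of the integrand at thin points in Theorem~\ref{thm:main}. Our results do not imply~\eqref{eq:micro} or Guth's sharp conjecture~\cite[Conjecture~2]{guth}, which concern the exact Euclidean and hyperbolic volumes of balls. In fact Theorem~\ref{thm:main} is false if $\epsilon(d)$ is the volume of the Euclidean unit ball (Remark~\ref{rem:euclid}).

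\subsection{Comment on the proof}
A conformal change makes the growth rate roughly equal to $1$. In the new metric we construct an equivariant partition of unity with bounded gradient wherever balls are not very thin. This is a localized form of Gromov's smoothing technique~\cite{gromov-vbc}.

For Theorem~\ref{thm:main} we slice $\tM$ repeatedly by almost minimal hypersurfaces and count the points that are left. The method is due to Papasoglu~\cite{papasoglu}. Alpert~\cite{alpert} applied it to simplicial volume and combined it with the Cantor bundles of~\cite{BS}. Zhang~\cite{zhang} tested minimality on neighborhoods of clusters, which corresponds to our testing on arbitrary functions.

It is known that the remaining points are thick at every scale. This does not suffice for us, since almost all of the volume near such a point may consist of thin points, where our integrand vanishes. We therefore minimize a \emph{weighted} area. The weight is the largest solution of a sub-mean value inequality. It forces the remaining points into the set where it equals $1$, and its integral is controlled by the volume of the thick points alone.

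Slicing loses constants. For Theorem~\ref{thm:sharp} we instead pull back closed forms, as in~\cite{BCG}, and use the isoperimetric inequality in the target to show that the very thin part of $M$ is negligible.

\subsection{Structure of the proof}
After fixing notation in Section~\ref{sec:prelim}, we construct the conformal metric and the partition of unity in Section~\ref{sec:metric}. Section~\ref{sec:weight} provides the weight and Section~\ref{sec:slices} the slices. Section~\ref{sec:forms} treats closed forms and is independent of the previous two. The main results are deduced in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

Let $\Gamma=\pi_1(M)$. All balls are open balls in $\tM$. We identify functions, subsets and finite measures on $M$ with their $\Gamma$-invariant lifts. For a measure $\nu$ on $M$ and $f\ge0$ on $\tM$ we have
\begin{equation}\label{eq:unfold}
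\int_{\tM}f\,d\nu=\int_M\sum_{\gamma\in\Gamma}f\circ\gamma\,d\nu .
\end{equation}

\subsection{Admissible maps}
An \emph{admissible map} is a map $\Phi=(\Phi_\gamma)_{\gamma\in\Gamma}$ from $\tM$ to the unit sphere of $\ell^2(\Gamma)$ such that $\Phi_\gamma(p)=\Phi_1(\gamma^{-1}p)$ and $\Phi_1$ is non-negative, Lipschitz and compactly supported. We put $|\nabla\Phi|^2=\sum_\gamma|\nabla\Phi_\gamma|^2$. The functions $\Phi_\gamma^2$ form a partition of unity with $\sum_\gamma|\nabla\Phi_\gamma^2|\le2|\nabla\Phi|$.

\subsection{Parametrised norms}\label{sub:norm}
Let $X$ be a Cantor set with a free continuous $\Gamma$-action and an invariant probability measure $\mu$. Such an action exists~\cite{HM}; see also~\cite[Theorem~2.1]{BS}. Let $F_k=\bbZ[\Gamma^{k+1}]$ be the standard resolution. An element of $C(X;\bbZ)\otimes_{\bbZ[\Gamma]}F_d$ is uniquely a finite sum $\sum a_\sigma\otimes\sigma$ over $\sigma\in\{1\}\times\Gamma^d$, and we give it the norm $\sum_\sigma\int_X|a_\sigma|\,d\mu$. Let $\calN_X(M)$ be the infimal norm of a cycle representing the image of $[M]$ under
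\[
H_d(M)\to H_d(\Gamma;\bbZ)\to H_d(\Gamma;C(X;\bbZ)).
\]
Integration over $X$ and Gromov's mapping theorem~\cite[Section~3.1]{gromov-vbc} give $\|M\|\le\calN_X(M)$.

The complex $F_*$ is the simplicial chain complex of a $\Delta$-complex model of $E\Gamma$. So for aspherical $M$ the number $\calN_X(M)$ also bounds the $X$-parametrised integral simplicial volume of~\cite[Section~3.2]{BS}.

\section{A metric adapted to the growth of balls}\label{sec:metric}

In~\ref{sub:partition} we construct an admissible map from growth bounds at radii that vary arbitrarily from point to point. In~\ref{sub:conformal} we normalize the growth rate.

\subsection{Partitions of unity}\label{sub:partition}

\begin{lemma}\label{lem:partition}
Let $0<\kappa\le1/100$ and $\ell\ge13\kappa^{-3}$. Let $k$ and $r$ be functions on $M$, bounded above and bounded below by positive constants, such that for all $p$
\[
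k(p)r(p)\ge\ell\qquad\text{and}\qquad V(p,r(p))\le e^{k(p)r(p)}\,V(p,\kappa r(p)).
\]
Then there is an admissible map with $2|\nabla\Phi|\le(1+15\kappa)k$ almost everywhere.
\end{lemma}

\begin{proof}
To each $p\in M$ assign integer powers $\lambda,\rho$ of $1+\kappa$ with
\[
(1+10\kappa)k(p)\le\lambda\le(1+12\kappa)k(p),\qquad(1+\kappa)\rho\le r(p)\le(1+\kappa)^2\rho .
\]
Then $\lambda\rho\ge\ell$ and $k(p)r(p)\le(1-4\kappa)\lambda\rho$. The triangle inequality gives
\begin{equation}\label{eq:stable}
V(q,\rho)\le e^{(1-4\kappa)\lambda\rho}\,V(q,3\kappa\rho)\qquad\text{for all }q\in B(p,\kappa\rho).
\end{equation}

We first treat a single pair $(\lambda,\rho)$. Let $D\subset\tM$ be a bounded Borel fundamental domain. Put
\[
\psi_q(z)=\bigl(e^{\lambda(\rho-\dist(q,z))/2}-1\bigr)_+,\qquad
\Psi_\gamma(q)=\frac{\|\psi_q\|_{L^2(\gamma D)}}{\|\psi_q\|_{L^2(\tM)}}.
\]
This is an admissible map. Since $|\nabla_q\psi_q|\le\frac\lambda2(\psi_q+1_{B(q,\rho)})$, we have
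\[
2|\nabla\Psi|(q)\le\lambda\bigl(1+V(q,\rho)^{1/2}/\|\psi_q\|_{L^2}\bigr).
\]
If $q$ satisfies~\eqref{eq:stable}, then
\[
\|\psi_q\|_{L^2}\ge\bigl(e^{(1-3\kappa)\lambda\rho/2}-1\bigr)V(q,3\kappa\rho)^{1/2}\ge\bigl(e^{\kappa\ell/2}-1\bigr)V(q,\rho)^{1/2}\ge\kappa^{-1}V(q,\rho)^{1/2}.
\]
So $2|\nabla\Psi|\le(1+\kappa)\lambda$ at almost all such points.

Only finitely many distinct pairs $(\lambda_i,\rho_i)$ occur. Order them so that $\lambda_1\le\lambda_2\le\cdots$. Let $\Psi^i$ be the corresponding maps, and let $E_i$ be the set of points to which the $i$-th pair is assigned. Choose $\vartheta_i\colon M\to[0,\pi/2]$ with Lipschitz constant $2\pi/(\kappa\rho_i)$ that equals $\pi/2$ within distance $\kappa\rho_i/4$ of $E_i$ and vanishes beyond distance $\kappa\rho_i/2$. Put
\[
a_i=\sin\vartheta_i\prod_{j<i}\cos\vartheta_j,\qquad\Phi_\gamma=\Bigl(\sum_i(a_i\Psi^i_\gamma)^2\Bigr)^{1/2}.
\]
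Then $\sum_ia_i^2=1$, so $\Phi$ is admissible. As each $\Psi^j$ has unit length,
\[
|\nabla\Phi|^2\le\sum_j|\nabla a_j|^2+\sum_ja_j^2|\nabla\Psi^j|^2 .
\]
Near a point of $E_i$ only the indices $j\le i$ contribute. So the second sum is at most $(1+\kappa)^2\lambda_i^2/4$. The $\vartheta_j$ are spherical coordinates of the vector $(a_j)$, and $\rho_j\ge\ell/\lambda_j$. Summing two geometric series, we bound the first sum by
\[
\sum_{j\le i}|\nabla\vartheta_j|^2\le\frac{4\pi^2}{\kappa^2}\sum_{j\le i}\rho_j^{-2}\le\frac{4\pi^2\lambda_i^2}{\kappa^4\ell^2}\le\frac{\kappa^2\lambda_i^2}4.
\]
Hence $2|\nabla\Phi|\le(1+2\kappa)\lambda_i\le(1+15\kappa)k$ almost everywhere on $E_i$.
\end{proof}

\subsection{The conformal change}\label{sub:conformal}
For $\ell,R>0$ we consider the auxiliary growth rate
\begin{equation}\label{eq:H}
H(p)=\min_{0<r\le R}\ \frac1r\max\Bigl\{\ell,\ \log\frac{V(p,r)}{r^d}\Bigr\}.
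\end{equation}
Quantities that refer to a metric $\bar g$ carry a bar.

\begin{proposition}\label{prop:metric}
For $0<\delta<1$ there is $\ell_0(d,\delta)$ with the following property. For all $\ell\ge\ell_0$ and $R>0$ there are a smooth metric $\bar g$ on $M$ and an admissible map $\Phi$ such that:
\begin{enumerate}
\item $d\overline{\vol}\le(1+\delta)H^d\,d\vol$.
\item $\bar V(p,t)\le2^dH(p)^d\,V(p,2t/H(p))$ for all $p$ and $0<t\le2$.
\item $2|\nabla\Phi|_{\bar g}\le(1+\delta)(1+\tau/\ell)$ almost everywhere, where $\tau(p)=\log^+(1/\bar V(p,2))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa=\delta/100$. Take $\ell_0\ge\max\{2d,13\kappa^{-3}\}$ so large that $d\log(2L)\le\kappa L$ for $L\ge\ell_0$. For $p\in\tM$ let $r=r(p)$ realize the minimum in~\eqref{eq:H}, and put $L=H(p)r\ge\ell$. Then $V(p,r)\le r^de^L$.

The function $1/H$ is $(2/\ell)$-Lipschitz. Indeed, let $t=\dist(p,q)$. If $t\le r/2$, testing $H(q)$ with the radius $r-t$ gives
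\[
\frac1{H(q)}\ge\frac{r-t}{L+2dt/r}\ge\frac rL-\frac tL\Bigl(1+\frac{2d}L\Bigr)\ge\frac1{H(p)}-\frac{2t}\ell .
\]
If $t>r/2$, the right hand side is negative.

Choose a smooth function $u$ with $H\le u\le(1+\delta)^{1/d}H$, and put $\bar g=u^2g$. This gives~(1). On $B(p,4/H(p))$ we have $\frac12\le u/H(p)\le2$, which gives~(2).

By~(2) we have $V(p,4/H(p))\ge(2H(p))^{-d}e^{-\tau(p)}$. Also $\kappa r\ge4/H(p)$. Therefore
\[
\log\frac{V(p,r)}{V(p,\kappa r)}\le L+d\log(2L)+\tau(p)\le(1+\kappa)(1+\tau(p)/\ell)L .
\]
So Lemma~\ref{lem:partition} applies with $k=(1+\kappa)(1+\tau/\ell)H$. This gives~(3).
\end{proof}

\section{A weight concentrated on the thick points}\label{sec:weight}

In this section $M$ carries an arbitrary Riemannian metric. We prove a maximal inequality in~\ref{sub:maximal} and construct the weight in~\ref{sub:weight}.

\subsection{A maximal inequality}\label{sub:maximal}
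For a bounded Borel function $u\ge0$ on $M$ let
\[
\calM u(p)=\sup_{0<s\le1}\frac1{V(p,3s)}\int_{B(p,s)}u .
\]
This is the maximal function of Nazarov--Treil--Volberg~\cite{NTV}, which needs no doubling hypothesis. Since our balls need not embed in $M$, we use a fractional form of Vitali's argument.

\begin{lemma}\label{lem:maximal}
We have $\int_M(\calM u)^2\le8\int_Mu^2$.
\end{lemma}

\begin{proof}
Let $t>0$, and let $E\subset M$ be a compact subset of the open set $\{\calM u>t\}$. Cover $E$ by the projections of balls $B_1,\dots,B_n$, ordered by non-increasing radius, with $\int_{B_i}u>t\vol(3B_i)$. Choose $a_1,a_2,\ldots\ge0$ successively, each as large as possible subject to
\[
\sum_{j\le i}a_j\sum_{\gamma}1_{\gamma B_j}\le1 .
\]
The left side takes finitely many values, so it equals $1$ at some point of $B_i$. If $\gamma B_j$ contains that point and $j\le i$, then $\gamma(3B_j)\supset B_i$. Thus $\sum_ja_j\sum_\gamma1_{\gamma(3B_j)}\ge1$ on $E$. By~\eqref{eq:unfold},
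\[
\vol(E)\le\sum_ja_j\vol(3B_j)\le\frac1t\sum_ja_j\int_{B_j}u\le\frac1t\int_Mu .
\]
Applying this to $u\cdot1_{\{u>t/2\}}$ gives $\vol\{\calM u>t\}\le\frac2t\int_{\{u>t/2\}}u$. Now integrate against $2t\,dt$.
\end{proof}

\subsection{Construction of the weight}\label{sub:weight}

\begin{proposition}\label{prop:weight}
For every $C\ge1$ there is $\epsilon_1=\epsilon_1(d,C)>0$ with the following property. Let
\[
K=\{p\in M\mid V(p,s)\ge\epsilon_1s^d\text{ for all }0<s\le1\}.
\]
For every $\eta\in(0,1)$ there is a continuous function $w\colon M\to[\eta,1]$ such that:
\begin{enumerate}
\item If $w(p)<1$, then $Cs^{-d}\int_{B(p,s)}w\le w(p)$ for some $s>0$.
\item $\int_Mw\le2\vol(K)+2\eta\vol(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\epsilon_1$ be smaller than $(4\cdot12^dC)^{-1}$ and smaller than the volume of the Euclidean unit ball. By compactness there is $s_1\in(0,1/3)$ with $V(p,s)\ge\epsilon_1s^d$ for all $p$ and all $s\le3s_1$. Put $s_0=\frac12s_1\eta^{1/(2d)}$ and
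\[
Tu(p)=\max\Bigl\{\eta,\ \min\Bigl\{1,\ C\min_{s_0\le s\le1}s^{-d}\int_{B(p,s)}u\Bigr\}\Bigr\}.
\]
The operator $T$ is monotone. It maps bounded Borel functions to continuous functions, and it turns $L^1$-convergence into uniform convergence. So the iterates $T^n1$ decrease to a continuous function $w$ with $Tw=w$. Property~(1) is immediate. Moreover,
\begin{equation}\label{eq:submean}
w(q)\le Ct^{-d}\int_{B(q,t)}w\qquad\text{if }w(q)>\eta\text{ and }s_0\le t\le1 .
\end{equation}

For~(2) we pass from $w$ to $\sqrt w$ in this sub-mean value inequality. Such a lowering of the exponent is known from the work of Fefferman--Stein~\cite{FS} and Li--Schoen~\cite{LS}. Let $p\notin K$ with $w(p)>\eta$. There is $s\in[s_1,1/3]$ with $V(p,3s)<\epsilon_1(3s)^d$. Let $q$ maximize $(s-\dist(p,q))^{2d}w(q)$ on the closed $s$-ball around $p$, and put $2t=s-\dist(p,q)$. Then
\[
(2t)^{2d}w(q)\ge s^{2d}w(p).
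\]
Hence $w(q)>\eta$ and $t\ge s_0$. By maximality, $w\le4^dw(q)$ on $B(q,t)\subset B(p,s)$. So~\eqref{eq:submean} gives $t^d\sqrt{w(q)}\le2^dC\int_{B(p,s)}\sqrt w$. It follows that
\[
s^d\sqrt{w(p)}\le4^dC\int_{B(p,s)}\sqrt w\le12^dC\epsilon_1s^d\,\calM\sqrt w\,(p)\le\tfrac14s^d\,\calM\sqrt w\,(p).
\]
By Lemma~\ref{lem:maximal}, the integral of $w$ over all such points $p$ is at most $\frac12\int_Mw$. The integral over the other points is at most $\vol(K)+\eta\vol(M)$.
\end{proof}

\section{Weighted minimal slices}\label{sec:slices}

In this section the metric is again arbitrary, and $w\colon M\to(0,1]$ is a continuous function. We prove the following result, in which $C_0=(4d+4)^d$.

\begin{proposition}\label{prop:slices}
There are finite measures $\nu_0,\dots,\nu_d$ on $M$ with $\nu_d=w\vol$ such that:
\begin{enumerate}
\item $\calN_X(M)\le\int_Mw^{-1}\,d\nu_0$.
\item $\int f\,d\nu_{j-1}\le2\int|\nabla f|\,d\nu_j$ for $1\le j\le d$ and all non-negative $f\in C_c^\infty(\tM)$.
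\item If $p\in\supp\nu_0$, then $w(p)\le C_0s^{-d}\int_{B(p,s)}w$ for all $s>0$.
\end{enumerate}
\end{proposition}

In~\ref{sub:colourings} we describe slicing in terms of chains, which avoids any discussion of general position. In~\ref{sub:minimal} we minimize.

\subsection{Colourings and iterated slices}\label{sub:colourings}
Fix a smooth triangulation of $M$. By a \emph{triangulation} of $\tM$ we mean the lift of a linear subdivision of it. Integral simplicial chains are identified with their subdivisions. To a locally finite $j$-chain $Z=\sum n_\Delta\Delta$ we attach the measure $\mathbf m(Z)=\sum|n_\Delta|\,w\,\mathcal H^j|_\Delta$.

A \emph{colouring} is an equivariant map $\varphi\colon X\times\tM\to\Gamma$ such that, for some triangulation and each of its open simplices $\Delta$, the restriction of $\varphi$ to $X\times\Delta$ is a locally constant function of $x\in X$ alone. Colourings exist because $\Gamma$ permutes the open simplices freely. By compactness, the points of $\tM$ that receive a given colour for some $x$ form a bounded set.

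Let $\varphi_0,\dots,\varphi_d$ be colourings. For $x\in X$ we define $(d-k)$-cycles $Z^x_\sigma$, indexed by $\sigma\in\Gamma^k$, by induction on $k\le d$. The cycle $Z^x_\emptyset$ is the locally finite fundamental cycle of $\tM$. For $\sigma\in\Gamma^k$ and $\gamma\in\Gamma$, let $W^x_{\sigma\gamma}$ be the part of $Z_\sigma^x$ whose open $(d-k)$-simplices have colour $\gamma$ under $\varphi_k(x,\cdot)$. For $k<d$ put $Z^x_{\sigma\gamma}=\partial W^x_{\sigma\gamma}$. Finally put
\[
m_j^x=\sum_{\sigma\in\Gamma^{d-j}}\mathbf m(Z^x_\sigma),\qquad m_j=\int_Xm_j^x\,d\mu(x).
\]
On a bounded set the first sum is finite and locally constant in $x$. The measures $m_j$ are $\Gamma$-invariant, and $m_d^x=w\vol$.

\begin{lemma}\label{lem:zigzag}
We have $\calN_X(M)\le\int_Mw^{-1}\,dm_0$.
\end{lemma}

\begin{proof}
Let $C_*$ be the chain complex of a triangulation adapted to all the colourings. For $0\le k\le d$, the equivariant family of formal sums $\sum_{\sigma\in\Gamma^{k+1}}\sigma\otimes W^x_\sigma$ defines an element
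\[
y_k\in C(X;\bbZ)\otimes_{\bbZ[\Gamma]}(F_k\otimes C_{d-k}),
\]
represented by the finitely many non-zero terms with $\sigma\in\{1\}\times\Gamma^k$.

Summing $W^x_{\gamma_0\dots\gamma_k}$ over $\gamma_k$ gives $\partial W^x_{\gamma_0\dots\gamma_{k-1}}$. Summing it over $\gamma_i$ with $i<k$ gives zero, because $\sum_{\gamma_i}Z^x_{\gamma_0\dots\gamma_i}=\partial Z^x_{\gamma_0\dots\gamma_{i-1}}=0$ and all later operations are linear. Hence $(\partial\otimes1)y_k=(-1)^k(1\otimes\partial)y_{k-1}$. So $y=y_0+\dots+y_d$ is a cycle in the total complex.

There are two equivariant chain maps $F_*\otimes C_*\to F_*$. The first applies the augmentation of $C_*$. The second applies the augmentation of $F_*$ and then a classifying chain map $C_*\to F_*$. Both preserve augmentations and map a free complex to a resolution, so they are equivariantly homotopic. The second sends $y$ to a cycle representing the image of $[M]$. The first sends $y$ to the cycle in which the coefficient of $\sigma\in\Gamma^{d+1}$ is the sum of the multiplicities of the $0$-chain $W_\sigma^x$. By~\eqref{eq:unfold} and the invariance of $\mu$, this cycle has norm at most $\int_Mw^{-1}dm_0$.
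\end{proof}

\subsection{Almost minimal colourings}\label{sub:minimal}
Let $\varepsilon>0$. We choose $\varphi_0,\dots,\varphi_{d-1}$ in this order. Given the earlier colourings, we choose $\varphi_k$ so that $m_{d-k-1}(M)$ is within $\varepsilon$ of its infimum. The colouring $\varphi_d$ is arbitrary.

\begin{lemma}\label{lem:minimal}
For every non-negative $f\in C^\infty_c(\tM)$ there is a number $n(f)$, independent of $\varepsilon$, such that for $1\le j\le d$
\[
\int_X\Bigl(\int f\,dm^x_{j-1}-2\int|\nabla f|\,dm_j^x\Bigr)_+d\mu(x)\le n(f)\,\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $D$ be a compact neighborhood of $\supp f$. The action on $X$ is free, and only finitely many translates of $D$ meet $D$. So there is a clopen partition $X=X_1\sqcup\dots\sqcup X_n$ such that each $X_i\times D$ is disjoint from its other translates. Fix $i$, and let $Y\subset X_i$ be the clopen set where the expression in parentheses is positive.

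Let $f'\ge0$ be a piecewise linear function supported in $D$. Take a triangulation adapted to $f'$ and to the colourings. Let $t>0$ differ from the values of $f'$ at the vertices, and put $U=\{f'>t\}$. Modify $\varphi_{d-j}$ by giving the colour $\gamma$ to $\gamma(Y\times U)$, for every $\gamma\in\Gamma$. The result is again a colouring.

The measures $m^x_{j-1}$ change only on the disjoint translates of $Y\times\overline U$. For $x\in Y$ the new measure vanishes on $U$, since the $Z^x_\sigma$ are cycles. The level set $\{f'=t\}$ cuts each $j$-simplex that it meets in a $(j-1)$-dimensional cell with two sides. So the new measure of $\partial U$ is at most $2a^x(t)$, where $a^x(t)$ is the $w$-weighted area of these cells, counted with the absolute multiplicities of all $Z_\sigma^x$ with $\sigma\in\Gamma^{d-j}$. Almost minimality gives
\[
\int_Y\bigl(m^x_{j-1}\{f'>t\}-2a^x(t)\bigr)d\mu(x)\le\varepsilon .
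\]
Integrate over $0<t<\max f'$ and apply the coarea formula on each $j$-simplex. This yields
\[
\int_Y\Bigl(\int f'\,dm^x_{j-1}-2\int|\nabla f'|\,dm_j^x\Bigr)d\mu(x)\le\varepsilon\max f',
\]
where the gradient is taken along the simplices. Now let $f'$ be the linear interpolation of $f$ on finer and finer edgewise subdivisions. Then $f'\to f$ uniformly and $|\nabla f'|\le|\nabla f|+o(1)$ on every simplex. Summing over $i$ proves the lemma with $n(f)=n\max f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slices}]
Apply Lemma~\ref{lem:minimal} to a function that is at least $1$ on a fundamental domain. By downward induction on $j$, the masses $m_j(M)$ stay bounded as $\varepsilon\to0$. Let $\nu_j$ be the weak limits of the $m_j$ along a common sequence $\varepsilon\to0$. Properties~(1) and~(2) follow from Lemmas~\ref{lem:zigzag} and~\ref{lem:minimal}.

For~(3) suppose that $w(p)>b:=C_0s^{-d}\int_{B(p,s)}w$. Let $B_j=B(p,js/(d+1))$. For $1\le j\le d$ choose a smooth cutoff function that equals $1$ on $B_j$, is supported in $B_{j+1}$, and has gradient at most $2(d+1)/s$. Applying Lemma~\ref{lem:minimal} to these $d$ functions gives
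\[
m_0^x(B_1)\le b+e(x),\qquad e\ge0,\qquad\int_Xe\,d\mu\to0\quad\text{as }\varepsilon\to0 .
\]
Choose $b'>b$ and a ball $B\subset B_1$ around $p$ on which $w\ge b'$. The chains have integer multiplicities, so $m_0^x(B)$ is either zero or at least $b'$. In both cases $m_0^x(B)\le e(x)\,b'/(b'-b)$. Hence $\nu_0(B)=0$.
\end{proof}

\section{Closed forms and the thin part}\label{sec:forms}

In this section $\Gamma$ is infinite, and $C$ denotes constants that depend only on $d$. An \emph{invariant form} $\Omega$ is a $\Gamma$-invariant family of smooth closed $d$-forms on the unit spheres of $\bbR^F\subset\ell^2(\Gamma)$, for the finite sets $F\subset\Gamma$, that is compatible with restriction. Suppose that $\Omega$ has comass at most $m$. For an admissible map $\Phi$ the form $\Phi^*\Omega$ descends to $M$, and
\begin{equation}\label{eq:comass}
|\Phi^*\Omega|\le m\,(4d)^{-d/2}\,(2|\nabla\Phi|)^d
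\end{equation}
by the inequality of arithmetic and geometric means. We improve on this bound on sets of small volume in~\ref{sub:jacobian}, and sum over scales in~\ref{sub:scales}.

\subsection{A local estimate}\label{sub:jacobian}
We use Almgren's isoperimetric inequality~\cite{almgren}. It says that every compactly supported integral $(d-1)$-cycle of mass $a$ in $\bbR^n$ bounds a compactly supported integral current of mass at most $Ca^{d/(d-1)}$, with $C$ independent of $n$.

\begin{lemma}\label{lem:jacobian}
Let $f\ge0$ be a compactly supported Lipschitz function on $\tM$. If $|\nabla\Phi|\le\Lambda$ almost everywhere on $O=\{f>0\}$, then
\[
\Bigl|\int f\,\Phi^*\Omega\Bigr|\le Cm\Lambda^d\vol(O)^{1/d}\int|\nabla f| .
\]
\end{lemma}

\begin{proof}
The image $\Phi(O)$ lies in some $\bbR^F$. Choose $\gamma\notin F$. The inverse stereographic projection from $\bbR^F$ to the unit sphere of $\bbR^{F\cup\{\gamma\}}$ is $2$-Lipschitz and fixes the unit sphere of $\bbR^F$. Pulling back along it extends $\Omega$ to an exact form on $\bbR^F$ of comass at most $2^dm$.

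Let $U\subset O$ be a compact smooth domain. By Stokes' theorem, $\int_U\Phi^*\Omega$ is the integral of $\Omega$ over any filling of $\Phi_*[\partial U]$. Together with the trivial bound this gives
\[
\Bigl|\int_U\Phi^*\Omega\Bigr|\le Cm\Lambda^d\min\bigl\{\vol(U),\area(\partial U)^{d/(d-1)}\bigr\}\le Cm\Lambda^d\vol(O)^{1/d}\area(\partial U).
\]
For smooth non-negative functions with compact support in $O$, the estimate follows by integrating over superlevel sets. Such functions approximate $f$ in $W^{1,1}$.
\end{proof}

\subsection{Summing over scales}\label{sub:scales}

\begin{proposition}\label{prop:forms}
For $0<\delta<1$ there is $\ell=\ell(d,\delta)\ge\ell_0$ such that, for every $R>0$, the metric $\bar g$ and the map $\Phi$ of Proposition~\ref{prop:metric} satisfy
\[
\Bigl|\int_M\Phi^*\Omega\Bigr|\le(1+\delta)^{2d+1}\,m\,(4d)^{-d/2}\,\overline{\vol}(M)
\]
for every invariant form $\Omega$ of comass at most $m$.
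\end{proposition}

\begin{proof}
We work in the metric $\bar g$ and omit the bars. The number $\theta=\theta(d,\delta)\in(0,1)$ is chosen at the end. Let $\ell$ be at least $\ell_0$, $\delta^{-1}\log(1/\theta)$ and $2d\log8$. For $j\ge0$ put
\[
\rho_j=8^{-j},\qquad T_j=\{p\mid V(p,\rho_j)\le\theta\rho_j^{2d}\},\qquad\chi_j=\bigl(1-4\dist(\cdot,T_j)/\rho_j\bigr)_+ .
\]
For large $j$ the set $T_j$ is empty and $\chi_j=0$. With $\eta_j=\chi_0\cdots\chi_j(1-\chi_{j+1})$ we have
\[
1=(1-\chi_0)+\sum_{j\ge0}\eta_j,\qquad|\nabla\eta_j|\le40/\rho_j .
\]

Where $\chi_0<1$ we have $V(p,1)>\theta$. There $2|\nabla\Phi|\le(1+\delta)^2$ by Proposition~\ref{prop:metric}(3). So~\eqref{eq:comass} gives
\begin{equation}\label{eq:thick}
\Bigl|\int_M(1-\chi_0)\Phi^*\Omega\Bigr|\le(1+\delta)^{2d}\,m\,(4d)^{-d/2}\vol(M).
\end{equation}

Now fix $j\ge0$ and write $\rho=\rho_j$. If $\eta_j(p)>0$, then
\begin{equation}\label{eq:doubling}
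\theta(\rho/8)^{2d}<V(p,\rho/8)\le V(p,\rho/2)\le\theta\rho^{2d}.
\end{equation}
In particular $\tau(p)\le(j+2)\ell$. So $|\nabla\Phi|\le j+3$ almost everywhere on $\{\eta_j>0\}$. For $z\in\tM$ put
\[
f_z(p)=\eta_j(p)\,\frac{(\rho/4-\dist(p,z))_+}{Q(p)},\qquad Q(p)=\int_{\tM}(\rho/4-\dist(p,z'))_+\,dz' .
\]
Then $\int f_z\,dz=\eta_j$. We have $Q(p)\ge\frac\rho8V(p,\rho/8)$ and $|\nabla Q|(p)\le V(p,\rho/4)$. So~\eqref{eq:doubling} gives $\int|\nabla f_z|(p)\,dz\le C/\rho$ for almost every $p$.

The set $\{f_z>0\}$ lies in the $\rho/2$-ball around each of its points. By~\eqref{eq:doubling} its volume is at most $\theta\rho^{2d}$. Apply Lemma~\ref{lem:jacobian} to $f_z$ and integrate over $z$ in a fundamental domain. Since $f_{\gamma z}(\gamma p)=f_z(p)$, formula~\eqref{eq:unfold} gives
\[
\Bigl|\int_M\eta_j\,\Phi^*\Omega\Bigr|\le Cm\,(j+3)^d\,\theta^{1/d}\rho_j\vol(M).
\]
The sum over $j$ is at most $Cm\theta^{1/d}\vol(M)$. Choose $\theta$ so that this is at most $\delta m(4d)^{-d/2}\vol(M)$, and add~\eqref{eq:thick}.
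\end{proof}

\section{Proofs of the main results}\label{sec:conclusion}

In~\ref{sub:integral} we combine the weight with the slices. In~\ref{sub:sharp} we apply Proposition~\ref{prop:forms} to two invariant forms. We close with two examples.

\subsection{The integral inequality}\label{sub:integral}

\begin{theorem}\label{thm:aux}
For suitable $\epsilon(d)>0$ and $\const(d)>0$ we have $\calN_X(M)\le\const(d)\int_Mh^d$ for every $M$ and every $(X,\mu)$ as in~\ref{sub:norm}.
\end{theorem}

\begin{proof}
Let $\ell=\ell_0(d,1/2)$ and $R>0$. Take $H$, $\bar g$ and $\Phi$ from Proposition~\ref{prop:metric} with $\delta=1/2$. Apply Proposition~\ref{prop:weight} to $\bar g$ with $C=2C_0$, which gives $\epsilon_1$, $K$ and a weight $w\ge\eta$. Then apply Proposition~\ref{prop:slices} to $\bar g$ and $w$. Up to~\eqref{eq:K}, distances and gradients refer to $\bar g$.

Let $S=\supp\nu_0$. Proposition~\ref{prop:weight}(1) and Proposition~\ref{prop:slices}(3) force $w=1$ on $S$. Hence $\calN_X(M)\le\nu_0(S)$, and $\bar V(p,1)\ge1/C_0$ for $p\in S$. On the $1$-neighborhood of $S$ we therefore have $\tau\le\log C_0$. So there $\sum_\gamma|\nabla\Phi_\gamma^2|\le\Lambda$ for a constant $\Lambda=\Lambda(d)$.

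Riemannian convolution~\cite{GW} is linear, commutes with isometries and preserves constants. Applied to the $\Phi_\gamma^2$ at a small scale, it gives a smooth equivariant partition of unity $(\phi_\gamma)$ with compact supports and with $\sum_\gamma|\nabla\phi_\gamma|\le2\Lambda$ on the closed $\frac12$-neighborhood of $S$.

Let $S_j$ be the closed $\frac j{2d}$-neighborhood of $S$. For $1\le j\le d$ choose a smooth function $\zeta_j\colon M\to[0,1]$ that equals $1$ on $S_{j-1}$, is supported in $S_j$, and has gradient at most $4d$. Proposition~\ref{prop:slices}(2) and~\eqref{eq:unfold} give
\[
\nu_{j-1}(S_{j-1})\le\int_{\tM}\zeta_j\phi_1\,d\nu_{j-1}\le2\int_{\tM}|\nabla(\zeta_j\phi_1)|\,d\nu_j\le(8d+4\Lambda)\,\nu_j(S_j).
\]
Thus $\nu_0(S)\le(8d+4\Lambda)^d\int_Mw\,d\overline{\vol}$. Use Proposition~\ref{prop:weight}(2) and let $\eta\to0$. With Proposition~\ref{prop:metric}(1) we obtain
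\begin{equation}\label{eq:K}
\calN_X(M)\le2(8d+4\Lambda)^d\,\overline{\vol}(K)\le3(8d+4\Lambda)^d\int_KH^d\,d\vol .
\end{equation}

Put $\epsilon(d)=e^{-2\ell}(4\ell)^{-d}\epsilon_1$. We claim that for $p\in K$
\begin{equation}\label{eq:claim}
V(p,r)\ge\epsilon(d)\,r^de^{H(p)r}\qquad\text{for all }0<r\le R .
\end{equation}
By Proposition~\ref{prop:metric}(2) we have $V(p,r)\ge4^{-d}\epsilon_1r^d$ for $r\le2/H(p)$. By monotonicity, $V(p,r)\ge(4\ell)^{-d}\epsilon_1r^d$ for $r\le2\ell/H(p)$. This gives~\eqref{eq:claim} in that range. If $2\ell/H(p)<r\le R$, then~\eqref{eq:H} forces $\log(V(p,r)/r^d)\ge H(p)r$. This proves the claim.

So on $K$ the function $H$ is at most $\inf_{0<r\le R}\frac1r\log^+\frac{V(p,r)}{\epsilon(d)r^d}$. For $R\ge1$ these functions are uniformly bounded, and they decrease to $h$ as $R\to\infty$. The theorem follows from~\eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
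Combine Theorem~\ref{thm:aux} with $\|M\|\le\calN_X(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For~(1) take $r=1$ and apply Jensen's inequality to the concave function $t\mapsto\log^d(e^d+t)$. For~(2) take a point where $h^d$ is at least its mean value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foliated}]
By Elek's theorem~\cite[Theorem~2]{elek}, the action $\alpha$ is measurably isomorphic to a free continuous action on a Cantor set $X$. Then $|M|^\alpha$ is the $X$-parametrised integral simplicial volume~\cite[Section~3.2]{BS}, so $|M|^\alpha\le\calN_X(M)$. Up to a dimensional constant, $|M|^\alpha$ bounds every $\ell^2$-Betti number by Schmidt's theorem~\cite{schmidt}; see also~\cite[Section~3.3]{BS}. The Euler characteristic is the alternating sum of the $\ell^2$-Betti numbers. Now apply Theorem~\ref{thm:aux}.
\end{proof}

\subsection{The sharp constant}\label{sub:sharp}

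\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If $\Gamma$ is finite, both left hand sides vanish. So let $\Gamma$ be infinite. Suppose that $\Omega$ is an invariant form of comass at most $m$ whose integral $I=\int_M\Phi^*\Omega$ is the same for all admissible maps. Choose $\delta'\in(0,1)$ with $(1+\delta')^{2d+2}\le1+\delta$. Let $\ell=\ell(d,\delta')$ be as in Proposition~\ref{prop:forms}, and put $A=e^\ell$. Then $H(p)\le\inf_{r\le R}\frac1r\log(A+V(p,r)/r^d)$. Propositions~\ref{prop:forms} and~\ref{prop:metric}(1) give, as $R\to\infty$,
\begin{equation}\label{eq:I}
|I|\le(1+\delta)\,m\,(4d)^{-d/2}\int_Mh_A^d .
\end{equation}
It remains to choose $\Omega$. Both choices are standard.

Ad (1). By duality and the mapping theorem~\cite{gromov-vbc}, $\|M\|$ is the supremum of $\langle\beta,[M]\rangle$ over the alternating invariant cocycles $\beta\colon\Gamma^{d+1}\to[-1,1]$. At a point $\xi$ of the sphere put $t_\gamma=\xi_\gamma^2$ and
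\[
\Omega=\sum_{\gamma_0,\dots,\gamma_d}\beta(\gamma_0,\dots,\gamma_d)\,t_{\gamma_0}\,dt_{\gamma_1}\wedge\dots\wedge dt_{\gamma_d}.
\]
In the coordinates $t_\gamma$ this is the Whitney form of $\beta$ on the full simplex with vertex set $\Gamma$. It is closed, and its integral over the face $[\gamma_0,\dots,\gamma_d]$ is $\beta(\gamma_0,\dots,\gamma_d)$. The map $(\Phi_\gamma^2)$ is affinely homotopic to an equivariant simplicial map, so $I=\langle\beta,[M]\rangle$. For orthonormal tangent vectors $v_1,\dots,v_d$, the Cauchy--Schwarz inequality and the Cauchy--Binet formula give
\[
|\Omega(v_1,\dots,v_d)|\le2^d\sum_{\gamma_1,\dots,\gamma_d}|\xi_{\gamma_1}\cdots\xi_{\gamma_d}|\,\bigl|\det\bigl(v_i(\gamma_j)\bigr)\bigr|\le2^d\sqrt{d!}.
\]
Now~\eqref{eq:I} gives~(1).

Ad (2). We use the barycenter method of~\cite{BCG}. Let $\Gamma$ act on $\widetilde N$ through $f_*$. Fix $o\in\widetilde N$ and put $b_\gamma=\log\cosh\dist(\cdot,\gamma o)$. These functions are smooth and proper, and $|\nabla b_\gamma|<1$. By Hessian comparison,
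\[
\nabla^2b_\gamma\ge\mathrm{Id}-\nabla b_\gamma\otimes\nabla b_\gamma>0 .
\]
Let $\bary(\xi)$ be the minimum point of $\sum_\gamma\xi_\gamma^2b_\gamma$. This map is equivariant and smooth on each finite-dimensional sphere. Let $\Omega$ be the pullback of the volume form of $\widetilde N$. The map $\bary\circ\,\Phi$ descends to a map homotopic to $f$, so $I=\deg(f)\vol(N)$.

At the point $\bary(\xi)$ put $P=\sum_\gamma\xi_\gamma^2\,\nabla b_\gamma\otimes\nabla b_\gamma$ and $Lv=\sum_\gamma\xi_\gamma v_\gamma\nabla b_\gamma$. Then $LL^*=P$ and $\operatorname{tr}P<1$. Differentiating $\sum_\gamma\xi_\gamma^2\nabla b_\gamma=0$ gives
\[
\Bigl(\sum_\gamma\xi_\gamma^2\nabla^2b_\gamma\Bigr)\circ D\bary=-2L .
\]
So the comass of $\Omega$ at $\xi$ is at most $2^d\sqrt{\det P}/\det(\mathrm{Id}-P)$.

For $d\ge3$ and a positive definite symmetric $d\times d$ matrix $P$ of trace $1$ one has
\[
\frac{\sqrt{\det P}}{\det(\mathrm{Id}-P)}\le\Bigl(\frac{\sqrt d}{d-1}\Bigr)^d
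\]
by~\cite[Appendix~B]{BCG}. The left side is monotone in $P$, so the bound also holds for our $P$. Thus we may take $m=(2\sqrt d/(d-1))^d$, and~\eqref{eq:I} gives~(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:guth}]
Apply Theorem~\ref{thm:sharp}(2) to the identity map. The mean value of $h_A^d$ is at least $(d-1)^d$. So some point $p$ satisfies $V(p,r)\ge r^d(e^{(d-1)r}-A)$ for all $r>0$. This exceeds $V_{\bbH^d}(r)$ once $r$ is large in terms of $d$ and $A(d,\delta)$.
\end{proof}

\subsection{Two examples}

\begin{example}\label{exa:cylinder}
Remove a small ball from a hyperbolic manifold, and attach a capped cylinder $S^{d-1}\times[0,L]$ by a fixed neck. At height $s\ge1$ on the cylinder we have $V(p,s)\le Cs$, and so $h(p)\le C/s$. Elsewhere $h\le C$. Here $C$ is independent of $L$. Hence $\int_Mh^d$ stays bounded as $L\to\infty$.

On the other hand, the volume tends to infinity, and $\sup_pV(p,R)$ grows exponentially in $R$, uniformly in $L$. Therefore
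\[
\inf_{R>0}\ R^{-d}\log^d\Bigl(2+R^{-d}\sup_pV(p,R)\Bigr)\cdot\vol(M)\to\infty .
\]
\end{example}

\begin{remark}\label{rem:euclid}
Suppose that $h$ is defined with the volume of the Euclidean unit ball in place of $\epsilon(d)$. Then $h$ vanishes wherever the scalar curvature is positive.

Take a hyperbolic manifold and finitely many small disjoint balls that cover all of it except a set of arbitrarily small volume. On each ball replace the metric by a nearby spherical one, interpolating in a very thin collar. The new metric is $2$-bi-Lipschitz to the old one, so $h\le2(d-1)$ everywhere. Moreover $h=0$ outside a set of arbitrarily small volume. Thus $\int_Mh^d$ can be made arbitrarily small, although $\|M\|>0$.
\end{remark}

\end{document}
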